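\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption*}{Assumption}
\newtheorem*{convention*}{Convention}
\numberwithin{equation}{section}

\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\varepsilon}
\def\ze{\zeta}
\def\la{\lambda}
\def\si{\sigma}
\def\Ga{\Gamma}
\def\De{\Delta}
\def\La{\Lambda}
\def\Om{\Omega}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\Id{\mathbb{I}}
\def\dd{\mathbf{d}}
\def\p{\partial}
\let\on=\operatorname

\title{Bronshtein's theorem of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

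\begin{abstract}
We prove that a $C^{nk-1,1}$-curve of monic hyperbolic polynomials of degree $n$ is the characteristic polynomial of a $C^{k-1,1}$-curve of real symmetric $n\times n$ matrices, and we bound the matrices in terms of the coefficients. The case $k=1$ is Bronshtein's theorem. The result holds on the whole H\"older scale and for the classes $C^k$, and the factor $n$ is optimal. As a consequence, the continuous roots of a $C^{2n-1,1}$-family are locally differences of convex functions, and in one parameter the roots can be chosen in $W^{2,1}_{\mathrm{loc}}$.
\end{abstract}

\maketitle

%----------------------------------------------------------------------
\section{Introduction}
%----------------------------------------------------------------------

How much of the smoothness of the coefficients of a polynomial is inherited by its roots? This question arises in perturbation theory and in the Cauchy problem for equations with multiple characteristics. In both settings the polynomials are often \emph{hyperbolic}, that is, they have only real roots.

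The basic result for monic hyperbolic polynomials of degree $n$ is due to Bronshtein \cite{Bronshtein79}: $C^{n-1,1}$ coefficients give locally Lipschitz roots. Wakabayashi \cite{Wakabayashi86} and Tarama \cite{Tarama06} obtained H\"older continuous roots from less regular coefficients. Colombini, Orr\`u, and Pernazza \cite{COP12} showed that in one parameter the roots can be chosen $C^1$ if the coefficients are $C^n$, and twice differentiable if they are $C^{2n}$. Parusi\'nski and Rainer \cite{PR15} gave an elementary proof of Bronshtein's theorem which bounds the Lipschitz constants in terms of the coefficients. They went on to construct Lipschitz and $C^1$ lifts of curves in orbit spaces of compact groups \cite{PR16}, and to prove that the roots depend continuously, in $W^{1,q}$ for $q<\infty$, on $C^n$ coefficients \cite{PR24}. See \cite{PRsurvey} for a survey.

These results do not continue to higher H\"older classes, since even $C^\infty$ coefficients need not admit $C^{1,\al}$ roots for any $\al>0$ \cite{BBCP06}. Smoother roots are available under extra hypotheses, such as finite order of contact \cite{AKLM98}. In degree two, however, there is an unconditional substitute. By a theorem of Bony \cite{Bony05}, a nonnegative $C^{2k}$-function $f$ of one variable equals $g^2+h^2$ with $g,h\in C^k$. Equivalently, $Z^2-f$ is the characteristic polynomial of the $C^k$-curve $\left(\begin{smallmatrix} g&h\\ h&-g\end{smallmatrix}\right)$. In arbitrary degree there is an algebraic counterpart: by Helton and Vinnikov \cite{HV07} and Hanselka \cite{Hanselka17}, a hyperbolic polynomial with coefficients in $\R[t]$ is the characteristic polynomial of a symmetric matrix over $\R[t]$.

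In this paper we show that Bronshtein's and Bony's theorems are two cases of one result, valid in all degrees and to all orders. If the coefficients have H\"older regularity of order $ns$, where $s>0$ is arbitrary, then the roots are the eigenvalues of a curve of real symmetric matrices with regularity of order $s$; see Theorem~\ref{main}, and Theorem~\ref{mainCk} for the classes $C^k$. For $s=1$ we recover Bronshtein's theorem with the bound \cite[(2.1)]{PR15}. To our knowledge the result is new whenever $n\ge3$ and $s>1$. The case $s=2$ gives new information on the roots themselves. In any number of parameters, the sum of the $i$ largest roots is semiconvex, so the gradients of the roots have bounded variation; in one parameter the roots can be chosen in $W^{2,1}_{\mathrm{loc}}$ (Theorem~\ref{main2}). Rainer \cite{Rainer22} had obtained such conclusions for eigenvalues of Hermitian matrices and for the roots of a fixed G{\aa}rding hyperbolic polynomial.

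The proof imitates the spectral curve of the algebraic case. We replace the coefficients by Taylor polynomials on the squares of a Whitney decomposition of the upper half-plane, and glue the resulting algebraic curves into one branched covering. The main point is that this can be done with few branch points: they satisfy a Carleson condition. A Riemann--Hilbert problem on the covering then provides the eigenvectors, with uniform bounds.

Several ingredients are borrowed. Splitting and rescaling are used as in \cite{AKLM98,PR15}, and the local scale \eqref{rho} is of the kind used by Fefferman and Phong \cite{FP78} and by Bony. Complex values of the parameter appear in \cite{Wakabayashi86}, and reading off smoothness from the $\bar\p$-derivative of an extension is Dyn'kin's method \cite{Dynkin93}. Lemma~\ref{frame} is an analytic version of the square root of the codifferent in \cite{Hanselka17}; spectral factorization was used to construct Hermitian determinantal representations in \cite{GKVW16}.

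The orders of regularity in our results are optimal; see Proposition~\ref{sharp}. Moreover, $W^{2,1}$ cannot be replaced by $W^{2,q}$ with $q>1$, because $W^{2,q}\subseteq C^{1,1-1/q}$.

\begin{convention*}
The letters $C$ and $c$ stand for positive constants which need not be the same at each occurrence; those with a subscript are fixed. For an interval or a disc $D$, we write $rD$ for its concentric dilate by the factor $r$. The length of a subset $E$ of a line is $|E|$, and the operator norm of a matrix $A$ is $|A|$.
\end{convention*}

%----------------------------------------------------------------------
\section{Bronshtein's theorem of higher order}
%----------------------------------------------------------------------

We study curves of monic polynomials
\[
 P_a(t)(Z)=Z^n+\sum_{j=1}^n a_j(t)Z^{n-j}
\]
which are hyperbolic for each $t$ in an open interval $I$. The ordered roots $\la_1(t)\le\dots\le\la_n(t)$ are continuous if the coefficients are. By a \emph{representation} of $P_a$ we mean a map $A$ with values in the space $\on{Sym}_n$ of real symmetric $n\times n$ matrices such that
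\[
 P_a(t)(Z)=\det(Z\Id-A(t)).
\]

Write $s>0$ as $s=k+\al$ with $k\in\N$ and $0<\al\le1$, and put $\La^s:=C^{k,\al}$. Thus $\La^1=C^{0,1}$ and $\La^2=C^{1,1}$. On open sets the H\"older condition is meant locally. For a bounded interval $J$ let
\[
 [f]_{s,J}:=\sup_{t\ne t'\in J}\frac{|f^{(k)}(t)-f^{(k)}(t')|}{|t-t'|^\al},
 \qquad
 \|f\|_{s,J}:=\sup_J|f|+|J|^s[f]_{s,J}.
\]

\begin{theorem}\label{main}
Let $s>0$ and let $P_a(t)$, $t\in I$, be a $\La^{ps}$-curve of hyperbolic polynomials of degree $n$ whose roots have multiplicity at most $p$. Then $P_a$ has a representation $A\in\La^s(I,\on{Sym}_n)$.

If $p=n$, then for all open intervals $I_0\Subset I_1\Subset I$ there is a representation on $I_0$ with
\begin{equation}\label{bound}
 \|A\|_{s,I_0}\le C(n,s,I_0,I_1)\,\max_j\|a_j\|_{ns,I_1}^{1/j}.
\end{equation}
\end{theorem}

The choice $p=n$ is always allowed. By Weyl's inequality, $|\la_j(t)-\la_j(t')|\le|A(t)-A(t')|$, so the case $s=1$ yields Bronshtein's theorem, which we shall not use.

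Theorem~\ref{main} does not extend to an arbitrary number of parameters. For instance, $Z^2-x_1^2-x_2^2-x_3^2$ has no representation differentiable at $0$, as $x_1^2+x_2^2+x_3^2$ is not a sum of two squares of linear forms. But the uniformity in \eqref{bound} has the following consequence.

\begin{theorem}\label{main2}
Let $U\subseteq\R^m$ be open and let $P_a(x)$, $x\in U$, be a $C^{2p-1,1}$-family of hyperbolic polynomials of degree $n$ whose roots have multiplicity at most $p$. Then:
\begin{enumerate}
\item The sum $\Sigma_i$ of the $i$ largest roots is locally semiconvex. If $p=n$ and $U_0\Subset U_1\Subset U$ are open with $U_0$ convex, then $\Sigma_i(x)+M|x|^2/2$ is convex on $U_0$ for
\[
 M=C(m,n,U_0,U_1)\,\max_j\|a_j\|^{1/j}_{C^{2n-1,1}(\overline U_1)}.
\]
\item Every continuous root is locally a difference of convex functions. In particular, its gradient has locally bounded variation.
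\item If $m=1$, then $P_a=\prod_j(Z-\mu_j)$ with $\mu_j\in C^1\cap W^{2,1}_{\mathrm{loc}}$. Every such factorization with differentiable $\mu_j$ has this regularity.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $p=n$ and let $\de>0$ be such that $U_1$ contains the $3\de$-neighborhood of $U_0$. For $x\in U_0$ and a unit vector $v$, Theorem~\ref{main} with $s=2$ gives a representation $A(t)$ of $P_a(x+tv)$, $|t|<\de$, with $|A''|\le M/n$ almost everywhere. By Ky Fan's maximum principle,
\[
 \Sigma_i(x+tv)+Mt^2/2=\max_E\big(\on{tr}(EA(t))+Mt^2/2\big),
\]
where $E$ runs through the orthogonal projections of rank $i$. The right-hand side is a maximum of convex functions. So $\Sigma_i+M|x|^2/2$ is convex along every segment in $U_0$. If $p<n$, we split $P_a$ locally into factors of degree at most $p$ (Lemma~\ref{split}) and apply the same argument to the direct sum of their representations.

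(2) Each ordered root has the form $\Sigma_i-\Sigma_{i-1}$. A continuous selection from finitely many differences of convex functions on an open convex set is again such a difference \cite[Lemma 4.8]{VZ89}.

(3) By \cite[Theorem 6.2]{Rainer22}, a $C^{1,1}$-curve of Hermitian matrices has a differentiable system of eigenvalues, and every such system belongs to $C^1\cap W^{2,1}_{\mathrm{loc}}$. Apply this to a $\La^2$-representation.
\end{proof}

The next theorem contains Bony's theorem ($n=2$). For $k=1$ it corresponds to the existence of $C^1$ roots \cite{COP12}.

\begin{theorem}\label{mainCk}
Let $k\ge1$ be an integer and let $P_a(t)$, $t\in I$, be a $C^{pk}$-curve of hyperbolic polynomials of degree $n$ whose roots have multiplicity at most $p$. Then $P_a$ has a representation $A\in C^k(I,\on{Sym}_n)$.
\end{theorem}

We close this section by showing that the orders $ps$, $2p$, and $pk$ cannot be lowered. It is enough to treat $p=n$, since one may multiply by constant linear factors.

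\begin{proposition}\label{sharp}
Let $n\ge2$ and $s>0$. There is a $\La^{ns}$-curve of hyperbolic polynomials of degree $n$ on $\R$ which has no $\La^{s'}$-representation near $0$ for any $s'>s$. If $s<2$, none of its continuous roots is a difference of convex functions near $0$.
\end{proposition}

\begin{proof}
Take $Q=Z^n+\sum_jq_jZ^{n-j}$ such that $Q+u$ has simple real roots $\mu_1(u)<\dots<\mu_n(u)$ for $|u|\le1$; they are nonconstant. Let $\chi\in C_c^\infty((1,2))$ equal $1$ on an interval $H$, and put $r_\nu=2^{-\nu^2}$ and $\chi_\nu(t)=r_\nu^s\chi(2^\nu t)$ for $\nu\ge1$. Let $P_a(t)$ have the roots $\chi_\nu(t)\mu_j(\sin(t/r_\nu))$ on $[2^{-\nu},2^{1-\nu}]$, and let $P_a(t)=Z^n$ elsewhere. Then $a_j=q_j\sum_\nu\chi_\nu^j$ is smooth for $j<n$. The terms of
\[
 a_n=\sum_\nu\chi_\nu^n\,\big(q_n+\sin(t/r_\nu)\big)
\]
have disjoint supports and $i$th derivatives $O(r_\nu^{ns-i})$, so $a_n\in\La^{ns}$.

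Suppose that $A$ is a $\La^{s'}$-representation. Let $t_\nu\in2\pi r_\nu\mathbb Z$ be nearest to the midpoint of $2^{-\nu}H$. On intervals exhausting $\R$, the curves $r_\nu^{-s}A(t_\nu+r_\nu t)$ have the eigenvalues $\mu_j(\sin t)$, and their $\La^{s'}$-seminorms are $O(r_\nu^{s'-s})$. A subsequence converges to a bounded polynomial, hence to a constant, which is absurd. Finally, the derivative of a continuous root has variation at least $c\,2^{-\nu}r_\nu^{s-2}$ on $2^{-\nu}H$ for large $\nu$, and this is unbounded if $s<2$.
\end{proof}

%----------------------------------------------------------------------
\section{Preliminaries}
%----------------------------------------------------------------------

The norm $\|\cdot\|_{s,J}$ is invariant under affine changes of the variable and does not increase when $J$ shrinks. Taylor's formula gives
\[
 |J|^i\sup_J|f^{(i)}|\le C\|f\|_{s,J}\quad(i<s),\qquad \|f\|_{s',J}\le C\|f\|_{s,J}\quad(s'\le s);
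\]
cf.\ \cite[Lemma 3.6]{PR15}. Hence $\|fg\|_{s,J}\le C\|f\|_{s,J}\|g\|_{s,J}$, and composition with smooth maps with bounded derivatives preserves boundedness in this norm. We use these facts without comment.

\subsection{Tschirnhausen form and splitting}

We say that $P_a$ is in \emph{Tschirnhausen form} if $a_1=0$. If it is also hyperbolic, then $\la_1\le0\le\la_n$ and $\sum_j\la_j^2=2|a_2|$, whence
\begin{equation}\label{dominant}
 |a_j|\le C(n)|a_2|^{j/2},\qquad \la_n-\la_1\ge c(n)|a_2|^{1/2}.
\end{equation}
The inverse function theorem gives the following; see \cite[Lemma 3.2]{PR15}.

\begin{lemma}\label{split}
Let $P_1,P_2$ be coprime monic complex polynomials. Every monic polynomial $P$ close to $P_1P_2$ is, in a unique way, a product of monic polynomials close to $P_1$ and $P_2$. The factors depend holomorphically on $P$.
\end{lemma}

\subsection{Perturbation of the roots}

For monic polynomials $P,Q$ of degree $n$ with roots $z_j,z_j'$, let $\dd(P,Q)$ be the minimum of $\max_j|z_j-z_j'|$ over all numberings. The usual exponent $1/n$ improves when the roots are not all equal.

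\begin{lemma}\label{perturb}
Let $n\ge2$. Suppose that the coefficients of $P$ and $Q$ are bounded by $M$ and differ by at most $\eta$, and that two roots of $P$ have distance at least $r>0$. Then $\dd(P,Q)\le C(n,M)\,(\eta/r)^{1/(n-1)}$.
\end{lemma}

\begin{proof}
Let $z$ be a root of $P+\theta(Q-P)$, $0\le\theta\le1$. Then $|z|\le C$ and so $|P(z)|\le C\eta$. Some root of $P$ has distance at least $r/2$ from $z$. Therefore $\min_j|z-z_j|\le\ep:=(2C\eta/r)^{1/(n-1)}$. By continuity in $\theta$, each component of the union of the closed discs of radius $\ep$ about the $z_j$ contains equally many roots of $P$ and of $Q$. Its diameter is at most $2n\ep$.
\end{proof}

\subsection{Estimates for algebraic functions}

A holomorphic function $h$ on a disc is \emph{algebraic of degree $\le d$} if $R(w,h(w))=0$ for a polynomial $R\ne0$ of degree at most $d$. Linear combinations of boundedly many such functions are algebraic of bounded degree. Taking $R$ irreducible, we see that a nonconstant $h$ assumes each value at most $d$ times. Inequalities of the following type are well known; cf.\ \cite{RY97}.

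\begin{lemma}\label{remez}
Let $h$ be algebraic of degree $\le d$ on an open disc $D$ of radius $r$.
\begin{enumerate}
\item If $E\subseteq\frac12\overline D$ is a subset of a line with $|E|\ge\theta r>0$, then $\sup_{\frac12D}|h|\le C(d,\theta)\sup_E|h|$.
\item If $h$ has no zero in $D$, then $\sup_{\frac12D}|h|\le C(d)\inf_{\frac12D}|h|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $D$ to be the unit disc. If (1) fails, there are nonconstant $h_\nu$ and sets $E_\nu$ with $|h_\nu|\le1$ on $E_\nu$ and $\sup_{\frac12D}|h_\nu|\to\infty$. Along a subsequence, the at most $2d$ points where $h_\nu\in\{0,1\}$ accumulate only in a finite set $F$. By Montel's theorem, $(h_\nu)$ is normal on $D\setminus F$. Since $|E_\nu|\ge\theta$, all $E_\nu$ meet a fixed compact subset of $D\setminus F$. So a subsequence is locally bounded on $D\setminus F$, in particular on some circle surrounding $\frac12D$. This contradicts the maximum principle.

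For (2), let $m$ be a median of $|h|$ on a diameter of $\frac12D$. Apply (1) to $h$ and to $1/h$ on the parts of this diameter where $|h|\le m$ and $|h|\ge m$, respectively.
\end{proof}

\subsection{Gluing of representations}

\begin{lemma}\label{glue}
Let $A_0,A_1$ be $\La^s$-representations of $P_a$ on a compact interval $J$. There is a representation $A$ on $J$ which equals $A_0$ near the left endpoint and $A_1$ near the right endpoint, and satisfies
\[
 \|A\|_{s,J}\le C(n,s)\max_{i=0,1}\|A_i\|_{s,J}.
\]
If $s$ is an integer and $A_0,A_1$ are $C^s$, then $A$ can be taken $C^s$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. We may assume that $J=[-1,1]$, that the $A_i$ have trace zero, and that $\|A_i\|_{s,J}\le1$. Note that $|A_0|=|A_1|$. Put $m(r)=\max_{|t|\le r}|A_0(t)|$.

Suppose first that $m(r)<r^s$ for all $r\in(0,1]$. Then the derivatives of the $A_i$ of order $<s$ vanish at $0$, and we take $A=A_0$ on $[-1,0]$ and $A=A_1$ on $[0,1]$. In the $C^s$ case we first make the $s$th derivatives agree. The matrices $A_i^{(s)}(0)=s!\lim_{t\to0}t^{-s}A_i(t)$ have the same eigenvalues, so they are conjugate by some $O\in\on{SO}(n)$. It suffices to conjugate $A_1$ by a smooth path in $\on{SO}(n)$, with universally bounded derivatives, which equals $O$ near $0$ and $\Id$ near $1$.

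Otherwise let $r\in(0,1]$ be maximal with $m(r)\ge r^s$. Then $m(r)=r^s$. It is enough to glue on $[-r,r]$, and the substitution $A_i\mapsto r^{-s}A_i(r\,\cdot)$ preserves the $\La^s$-seminorm. So we may assume that $\|A_i\|_{s,J}\le2$ and $|A_0(t_1)|=1$ for some $t_1\in J$. As the trace is zero, the spectrum of $A_i(t_1)$ has a gap of length at least $1/n$. The gap persists on an interval $J'\subseteq J$ of length $c(n,s)$ containing $t_1$. By the Riesz formula, the spectral projections below and above the gap are bounded in $\La^s(J')$. Apply them to the respective vectors of a positively oriented orthonormal eigenbasis of $A_i(t_1)$ and orthonormalize. If $c(n,s)$ is small, this gives $U_i:J'\to\on{SO}(n)$, bounded in $\La^s$, such that $U_i^TA_iU_i$ is block diagonal with two blocks. Corresponding blocks for $i=0,1$ have the same characteristic polynomial.

Divide $J'$ into thirds. On the first third we modify $U_0$, away from the middle third, so that it equals $\Id$ near the left endpoint of $J'$: we make it constant there by a smooth change of the parameter and then multiply by a smooth path in $\on{SO}(n)$. We modify $U_1$ likewise on the last third. Let $A$ be $U_0^TA_0U_0$ on the first third and $U_1^TA_1U_1$ on the last third. On the middle third we glue the blocks by the induction hypothesis. Finally, let $A=A_0$ to the left of $J'$ and $A=A_1$ to the right. All these operations preserve the class $C^s$.
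\end{proof}

\begin{lemma}\label{patch}
Let $G\subseteq\R$ be open and let $r:G\to(0,\infty)$ be such that $J_t:=[t-r(t),t+r(t)]\subseteq G$ and $\frac12\le r(t')/r(t)\le2$ for $t'\in J_t$. Suppose that $P_a$ has on each $J_t$ a representation $A_t$ with $\|A_t\|_{s,J_t}\le m(t)$. Then it has a representation $A\in\La^s(G)$ with
\[
 \|A\|_{s,\frac12J_t}\le C(n,s)\sup_{J_t}m,\qquad t\in G.
\]
If $s$ is an integer and all $A_t$ are $C^s$, then $A$ can be taken $C^s$.
\end{lemma}

\begin{proof}
In each component of $G$ choose $t_0$ and set $t_{\nu\pm1}=t_\nu\pm r(t_\nu)/8$ for $\pm\nu\ge0$. The intervals $[t_\nu,t_{\nu+1}]$ cover the component, since $r$ is locally bounded away from $0$. The length of such an interval lies between $r(t')/16$ and $r(t')/4$ for each of its points $t'$. So it is contained in $J_{t_\nu}\cap J_{t_{\nu+1}}$, and on it we glue $A_{t_\nu}$ to $A_{t_{\nu+1}}$ by Lemma~\ref{glue}. If it meets $\frac12J_t$, then its length lies between $r(t)/32$ and $r(t)/2$, and it is contained in $J_t$. This gives the bound.
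\end{proof}

\subsection{Projections attached to a covering}

Let $B$ be a finite subset of the upper half-plane $\HH$ and let $\pi:X\to\HH\setminus B$ be an $n$-sheeted covering, not necessarily connected. Put
\[
 \be(w)=\prod_{b\in B}\frac{w-b}{w-\bar b}.
\]

\begin{lemma}\label{frame}
There is a holomorphic map $\Pi$ from $X$ to the complex symmetric $n\times n$ matrices with the following properties.
\begin{enumerate}
\item For each fiber $\{x_1,\dots,x_n\}$ and all $z_j\in\C$, the matrix $\sum_jz_j\Pi(x_j)$ has the characteristic polynomial $\prod_j(Z-z_j)$.
\item Along each sheet over a strip $0<\on{Im}w<\ep$ disjoint from $B$, the map $\Pi$ extends continuously to $\R$, with real values.
\item $|\Pi(x)|\le|\be(\pi(x))|^{-1+1/n}$ for all $x\in X$.
\end{enumerate}
\end{lemma}

We need two classical facts. Every holomorphic vector bundle on $\C$ is trivial \cite[\S30]{Forster81}. Every smooth positive definite matrix function on the unit circle equals $G^*G$, where $G$ and $G^{-1}$ are holomorphic in the unit disc and continuous on its closure (spectral factorization; see \cite{CG81}).

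\begin{proof}
Identify $\HH$ with the unit disc by a M\"obius map and extend the covering to $\C\setminus B$. The fundamental group of $\C\setminus B$ is free on loops $\ga_b$ around the points $b\in B$. In the permutation matrix describing the monodromy along $\ga_b$, change the sign of one entry in each cycle of even length. A cycle of length $m$ then contributes as eigenvalues the solutions of $z^m=(-1)^{m-1}$. These are $e^{2\pi i\theta}$ with $\theta=\frac{2j-m+1}{2m}$, $0\le j<m$, so that
\[
 |\theta|\le\kappa:=\frac{n-1}{2n}<\frac12.
\]
Since the group is free, the modified matrices are the monodromy of a flat vector bundle on $\C\setminus B$. Its local flat coordinates are indexed by the sheets of $X$ and are well defined up to sign. Near $b$ choose a multivalued flat orthonormal frame $f_1,\dots,f_n$ of eigenvectors of the monodromy, with eigenvalues $e^{2\pi i\theta_j}$, $|\theta_j|\le\kappa$. Extend the bundle over $b$ by declaring the single-valued sections $(w-b)^{-\theta_j}f_j$ to be a frame.

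Write a global holomorphic frame of the extended bundle in flat coordinates, as the columns of a matrix $V$. Then $V$ is holomorphic and invertible off $B$. Its rows are indexed by the points of the fiber and are defined up to sign. At $b\in B$,
\begin{equation}\label{growth}
 |V^{\pm1}(w)|=O(|w-b|^{-\kappa}).
\end{equation}
The matrix $V^*V$ is single-valued. Factor it as $G^*G$ on the circle and replace $V$ by $VG^{-1}$ on the closed disc. Now $V$ is unitary on the circle.

The matrix $S=V^TV$ is single-valued as well, and $S^{\pm1}$ have removable singularities by \eqref{growth}. They are unitary on the circle, so $|S^{\pm1}|\le1$ in the disc. Thus $S$ is unitary and holomorphic, hence constant. Let $U$ be a square root of $S$ which is a polynomial in $S$; it is symmetric and unitary. After replacing $V$ by $VU^{-1}$ we have $V^TV=\Id$. On the circle $V$ is both orthogonal and unitary, and therefore real.

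Put $\Pi(x)=v^Tv$, where $v$ is the row of $V$ indexed by $x$. Then (2) holds, and so does (1), because $\sum_jz_j\Pi(x_j)=V^{-1}\on{diag}(z_j)V$. The function $\log|V|+\kappa\log|\be|$ is subharmonic off $B$, bounded above by \eqref{growth}, and zero on the circle. So it is nonpositive, which gives (3).
\end{proof}

%----------------------------------------------------------------------
\section{Proof of Theorem~\ref{main}}
%----------------------------------------------------------------------

\subsection{First reductions}

We begin with \eqref{bound}; the first assertion of the theorem is deduced from it in Subsection~\ref{ssec:global}. We may suppose that $n\ge2$. If $\tilde A$ represents $P_{\tilde a}(Z):=P_a(Z-a_1/n)$, then $\tilde A-\frac{a_1}n\Id$ represents $P_a$. The coefficient $\tilde a_j$ is a weighted homogeneous polynomial of degree $j$ in the $a_i$, where $a_i$ has weight $i$. Hence it suffices to prove \eqref{bound} for polynomials in Tschirnhausen form.

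Let $\ell$ be the largest integer smaller than $2s$, and put
\[
 N=ns,\qquad \si=\frac{N-\ell/2}{n-1},\qquad \tau=\frac{s+\si}2.
\]
Then $s<\tau<\si$.

\subsection{A nondegeneracy assumption}

Most of the work concerns the following situation, to which the general case will be reduced by rescaling.

\begin{assumption*}
$P_a$ is a $\La^N$-curve of hyperbolic polynomials in Tschirnhausen form on $[-1,1]$, and for some $M\ge1$,
\[
 \max_j\|a_j\|_{N,[-1,1]}\le M,\qquad \max_{0\le i\le\ell}|a_2^{(i)}(0)|\ge M^{-1}.
\]
\end{assumption*}

\begin{proposition}\label{local}
There are $\de,C>0$, depending only on $n,s,M$, such that every $P_a$ satisfying the Assumption has a representation on $[-\de,\de]$ with $\|A\|_{\tau,[-\de,\de]}\le C$.
\end{proposition}

The proof ends in Subsection~\ref{ssec:matrix}. Until then all constants depend only on $n,s,M$.

We may assume that \emph{all roots of $P_a(t)$ are simple for all $t\in[-1,1]$}. Indeed, $(1+\ep\p_Z)^{n-1}P_a$ has simple real roots for $\ep>0$ \cite{Nuij68}. Its Tschirnhausen form tends to $P_a$ in $\La^N$ as $\ep\to0$, and so it eventually satisfies the Assumption with $2M$. Uniformly bounded representations of these polynomials have a limit point by the Arzel\`a--Ascoli theorem.

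\subsection{Taylor approximation}

There are $i\le\ell$ and a constant $\de_0\le1$ such that $|a_2^{(i)}|\ge(2M)^{-1}$ on $[-\de_0,\de_0]$. It follows that, for a small constant $c_1$,
\begin{equation}\label{sublevel}
 \big|\{t\in[-\de_0,\de_0]:|a_2(t)|<c_1r^\ell\}\big|\le r,\qquad 0<r\le1.
\end{equation}
For otherwise this set would contain $i+1$ points with mutual distances at least $r/(2\ell+2)$. The divided difference of $a_2$ at these points would be at most $Cc_1$ in modulus, whereas it is a value of $a_2^{(i)}/i!$.

We call $J$ \emph{dyadic of generation $\nu\ge0$} if it is one of the closed intervals obtained from $[-8\de,8\de]$ by $\nu$ bisections. Let $t_J$ be its midpoint and put
\[
 D_J=\{w\in\C:|w-t_J|<20n|J|\},\qquad J^*=\R\cap\tfrac12\overline D_J.
\]
We fix $\de$ so small that every $D_J$ lies in $\{|w|<\de_0\}$. By \eqref{sublevel},
\[
 E_J:=\{t\in J^*:|a_2(t)|\ge c_1|J|^\ell\}\quad\text{satisfies}\quad|J^*\setminus E_J|\le|J|.
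\]

Let $T_J(w)(Z)$ be obtained from $P_a$ by replacing each $a_j$ by its Taylor polynomial at $t_J$ of degree $\lceil N\rceil-1$. Its coefficients are bounded for $|w|\le1$. By Taylor's formula, coefficientwise,
\begin{equation}\label{taylor}
 |T_J-P_a|\le C|J|^N\ \text{ on }D_J\cap\R,\qquad
 |T_J-T_{J'}|\le C|J|^N\ \text{ on }D_J\ \text{ if }t_{J'}\in D_J.
\end{equation}
Hence \eqref{dominant} and Lemma~\ref{perturb} give
\begin{equation}\label{close}
 \dd(P_a(t),T_J(t))\le C_1|J|^\si,\qquad t\in E_J.
\end{equation}

Let $S_J\subseteq\C$ be the zero set of the discriminant of the square-free part of $T_J\in\C[w][Z]$. It has at most $C$ points. On a disc disjoint from $S_J$, the roots of $T_J$ are holomorphic functions, any two of which agree everywhere or nowhere. The sums of $i$ of the $n$ roots of $T_J$ are the roots of a monic polynomial whose coefficients are polynomials in $w$ of bounded degree. So we can fix a constant $d$ such that every holomorphic function whose values are such sums is algebraic of degree $\le d$.

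\subsection{Good and bad intervals}

The constant $K$ in the next definition will be fixed in Lemma~\ref{hole}.

\begin{definition}
Let $1\le i<n$. A dyadic interval $J$ is
\begin{itemize}
\item \emph{$i$-wide} if $\la_{i+1}-\la_i>K|J|^\si$ on a subset of $E_J$ of measure greater than $|J|$;
\item \emph{$i$-split} if there is a holomorphic function $h$ on $D_J$, algebraic of degree $\le d$, with $|h-(\la_1+\dots+\la_i)|\le nC_1|J|^\si$ on $E_J$;
\item \emph{$i$-bad} if it is $i$-wide and not $i$-split.
\end{itemize}
It is \emph{bad} if it is $i$-bad for some $i$, and \emph{good} otherwise.
\end{definition}

\begin{lemma}\label{hole}
There are constants $K$ and $c_2\le1$ with the following property. If $J$ is $i$-wide, then there is a disc $D_J'$ of radius $c_2|J|$, centered in $J^*$, such that every dyadic $J'$ with $D_{J'}\subseteq D_J'$ is $i$-split.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $K\ge4C_1$. Since $S_J$ has boundedly many points, for small $c_2$ there is $t_0\in E_J$ with $\la_{i+1}(t_0)-\la_i(t_0)>K|J|^\si$ and $\on{dist}(t_0,S_J)\ge2c_2|J|$. Let $D_J'$ be centered at $t_0$. By \eqref{close}, the holomorphic roots $\mu_j$ of $T_J$ on $2D_J'$ can be numbered so that $|\mu_j(t_0)-\la_j(t_0)|\le C_1|J|^\si$.

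For $j\le i<m$ we get $|\mu_m(t_0)-\mu_j(t_0)|\ge\frac12(\la_m(t_0)-\la_j(t_0))>0$. So $\mu_m-\mu_j$ has no zero in $2D_J'$, and by Lemma~\ref{remez}(2),
\[
 |\mu_m-\mu_j|\ge c_3\big(\la_m(t_0)-\la_j(t_0)\big)\quad\text{on }D_J'.
\]
Thus the \emph{lower group} $\mu_1(w),\dots,\mu_i(w)$ has distance at least $c_3K|J|^\si$ from the \emph{upper group} $\mu_{i+1}(w),\dots,\mu_n(w)$. Moreover, $|\mu_n-\mu_1|\ge c|J|^{\ell/2}$ on $D_J'$, by \eqref{dominant}. If $D_{J'}\subseteq D_J'$, then \eqref{taylor} and Lemma~\ref{perturb} yield
\[
 \dd(T_J,T_{J'})\le C_2|J|^\si\ \text{ on }D_J',\qquad
 \dd(T_J,P_a)\le C_2|J|^\si\ \text{ on }D_J'\cap\R.
\]

Fix $K$ with $c_3K>C_1+2C_2$. For $w\in D_J'$, exactly $i$ roots of $T_{J'}(w)$ lie within $C_2|J|^\si$ of the lower group, and the others lie that close to the upper group. The sum $h(w)$ of these $i$ roots is holomorphic, by Lemma~\ref{split}, and algebraic of degree $\le d$. For real $t\in D_J'$, the roots of $P_a(t)$ are divided in the same way. Those near the lower group are $\la_1(t),\dots,\la_i(t)$: this holds at $t_0$, and hence everywhere by continuity. For $t\in E_{J'}$, the matching given by \eqref{close} for $J'$ moves each root by at most $C_1|J'|^\si\le C_1|J|^\si$, so it respects the division. Therefore $|h-(\la_1+\dots+\la_i)|\le iC_1|J'|^\si$ on $E_{J'}$.
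\end{proof}

\begin{lemma}\label{carleson}
There are only finitely many bad intervals, and for every interval $H$,
\[
 \sum_{J\subseteq H,\ J\text{ bad}}|J|\le C|H|.
\]
\end{lemma}

\begin{proof}
The roots of $P_a$ are simple, hence uniformly separated on $[-1,1]$. If $J$ is small enough (depending on $P_a$), the roots of $T_J$ on $D_J$ are close to those of $P_a(t_J)$. They are then simple and holomorphic on $D_J$, and $J$ is $i$-split for all $i$, by \eqref{close}. This proves the first assertion.

Fix $i$ and put $H_J=\R\cap\frac12D_J'$ for $i$-bad $J$. Then $H_J\subseteq D_J$ and $|H_J|=c_2|J|$. If $H_J$ meets $H_{J'}$, then $|J'|\ge c|J|$; otherwise $D_{J'}\subseteq D_J'$, and $J'$ would be $i$-split. By symmetry, $|J|$ and $|J'|$ are comparable. Consequently each point lies in boundedly many $H_J$. For $J\subseteq H$, the $H_J$ are contained in a fixed dilate of $H$, and the estimate follows.
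\end{proof}

\begin{lemma}\label{good}
If $J$ is good, there are holomorphic functions $h_{J,1},\dots,h_{J,n}$ on $D_J$, algebraic of bounded degree, such that $|h_{J,j}-\la_j|\le C|J|^\si$ for all $j$ on $J^*$, outside a set of measure at most $n|J|$.
\end{lemma}

\begin{proof}
Let $0=i_0<i_1<\dots<i_r=n$, where $i_1,\dots,i_{r-1}$ are the indices $i$ for which $J$ is $i$-split. Let $g_1,\dots,g_{r-1}$ be the corresponding holomorphic functions, and $g_0=g_r=0$; recall that $\sum_j\la_j=0$. For the remaining indices $J$ is not $i$-wide. So, outside a set of measure at most $n|J|$, the points of $J^*$ lie in $E_J$ and satisfy $\la_{i+1}-\la_i\le K|J|^\si$ for all these indices. It suffices to take $h_{J,j}=(g_q-g_{q-1})/(i_q-i_{q-1})$ for $i_{q-1}<j\le i_q$.
\end{proof}

Applying Lemma~\ref{remez}(1) to $h_{J,j}-\la_j(t_J)$, we obtain
\begin{equation}\label{limit}
 \sup_{\frac12D_J}|h_{J,j}-\la_j(t_J)|\le C\big(|J|^\si+\sup_{J^*}|\la_j-\la_j(t_J)|\big).
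\end{equation}

\subsection{Local models}

To each dyadic $J$ we attach an $n$-sheeted covering $X_J$ with a holomorphic function $\ze_J$.
\begin{itemize}
\item If $J$ is good, then $X_J=D_J\times\{1,\dots,n\}$ and $\ze_J(w,j)=h_{J,j}(w)$.
\item If $J$ is bad, then $X_J$ is the disjoint union of the zero sets over $D_J\setminus S_J$ of the irreducible factors of $T_J$, repeated according to multiplicity, and $\ze_J$ is the coordinate $Z$.
\end{itemize}
In both cases $|\ze_J|\le C$ over $\frac12D_J$. For $t\in J^*$ outside a set of measure at most $n|J|$, the fiber over $t$ can be numbered so that
\begin{equation}\label{model}
 |\ze_J(x_j)-\la_j(t)|\le C|J|^\si,\qquad j=1,\dots,n;
\end{equation}
for good $J$ the given numbering will do.

Next we choose the lines along which the models will be glued. Consider the squares $W_J=\{w:\on{Re}w\in J,\ |J|\le\on{Im}w\le2|J|\}$. Call $J$ and $J'$ \emph{adjacent} if $W_J\cap W_{J'}\ne\emptyset$. Adjacent intervals meet, and their lengths differ at most by a factor $2$. We enlarge $W_J$ to a closed rectangle $R_J\subseteq\frac12D_J$ by moving each side outwards by at most $|J|/10$. If $J,J'$ are not adjacent, then $\on{dist}(R_J,R_{J'})\ge c\max\{|J|,|J'|\}$.

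We choose the sides one after another. For all $J'$ adjacent to $J$, we require the line through a side of $R_J$ to have distance at least $c|J|$ from $S_{J'}$ and from the lines through the parallel sides of $R_{J'}$ chosen earlier. This is possible for small $c$, as only boundedly many positions have to be avoided.

Let $\Ga=\bigcup_J\p R_J$. Its \emph{vertices} are the points where a horizontal and a vertical side meet. They divide the sides into closed segments, the \emph{edges}. Each $R_J$ contains boundedly many vertices and edges. By construction, a side of $R_J$ has distance at least $c|J|$ from every other side parallel to it. Hence:
\begin{equation}\label{grid}
\parbox{0.82\textwidth}{an edge $e\subseteq R_J$ has length at least $c|J|$, and distance at least $c|J|$ from $S_J$, from all sets $S_{J'}\cap R_{J'}$, and from all vertices other than its endpoints.}
\end{equation}

\begin{lemma}\label{match}
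Let $e\subseteq R_J\cap R_{J'}$ be an edge. The sheets of $X_J$ and $X_{J'}$ over $e$ can be paired so that $|\ze_J-\ze_{J'}|\le C|J|^\si$ on paired sheets. If $J$ and $J'$ are both good, we may pair the sheets with equal numbers.
\end{lemma}

\begin{proof}
The intervals are adjacent, say $|J|\le|J'|\le2|J|$. Since $|J^*\cap J'^*|\ge10n|J|$, there is a set $E\subseteq J^*\cap J'^*$ with $|E|\ge7n|J|$ on which \eqref{model} holds for both models.

Let $S=S_J\cup S_{J'}$, let $w_1$ be an endpoint of $e$, and let $r=c|J|$ with $c$ small. By \eqref{grid}, a disc of radius $r$ about a point of $S$ misses $e$ and is seen from $w_1$ under an angle at most $Cr/|J|$. As $\on{Im}w_1$ and $|t-w_1|$, $t\in J^*$, are comparable to $|J|$, the points $t\in J^*$ for which $[t,w_1]$ meets such a disc form a set of measure at most $Cr$. Here $C$ does not depend on $c$. After removing these points from $E$ we still have $|E|\ge|J|$. Choose $t_0\in E$ such that $E\cap[t_0-r/2,t_0+r/2]$ has measure at least $r/C$.

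The path formed by $[t_0,w_1]$ and $e$ lies in $\frac12\overline D_J\cap\frac12\overline D_{J'}$ and has distance at least $r$ from $S$. So both coverings are trivial over each disc of radius $r$ centered on it. Over the disc about $t_0$, one of the $n!$ pairings satisfies the desired estimate on a subset of $[t_0-r/2,t_0+r/2]$ of measure at least $r/C$, by \eqref{model}. If both intervals are good, the pairing by numbers does. The differences $\ze_J-\ze_{J'}$ on paired sheets are algebraic of bounded degree, so Lemma~\ref{remez}(1) extends the estimate to $|w-t_0|\le r/2$. Continue the pairing along the path, moving the center in steps of length at most $r/4$ and applying Lemma~\ref{remez}(1) each time. Boundedly many steps cover $e$.
\end{proof}

\subsection{The covering}

Let $\Om=\{w:|\on{Re}w|<8\de,\ 0<\on{Im}w<8\de\}$. A \emph{face} is a component of $\HH\setminus\Ga$ which meets $\Om$. For each face $F$ choose $J(F)$ with $F\subseteq R_{J(F)}$.

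Over $\overline F\cap\Om$, with the vertices removed, take the covering $X_{J(F)}$. Glue these coverings along the edges by the pairings of Lemma~\ref{match}, always using the pairing by numbers between two good models. If all faces at a vertex carry good models, the sheets are numbered consistently around it, and we extend the covering over this vertex. We obtain an $n$-sheeted covering $\pi:X\to\Om\setminus B$, where $B\subseteq\Om$ consists of the vertices of $F$ and the points of $S_{J(F)}\cap F$, for the faces $F$ with $J(F)$ bad. Over the faces, the functions $\ze_{J(F)}$ define a holomorphic function $\ze$ with $|\ze|\le C$.

Each $b\in B$ lies in $R_J$ for some bad $J$, and each $R_J$ contains boundedly many points of $B$. By Lemma~\ref{carleson}, $B$ is finite and
\begin{equation}\label{packing}
 \sum_{b\in B,\ |b-t|\le r}\on{Im}b\le Cr,\qquad t\in\R,\ r>0.
\end{equation}
The inclusion $\Om\setminus B\subseteq\HH\setminus B$ is a homotopy equivalence. So the covering extends to $\HH\setminus B$, and Lemma~\ref{frame} provides a map $\Pi$.

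\begin{lemma}\label{edge}
For every edge $e\subseteq R_J$ we have $\int_e|\be(w)|^{-1+1/n}\,|dw|\le C|J|$.
\end{lemma}

\begin{proof}
Let $w=t+iy\in e$. Since $|w-\bar b|\ge\max\{y,|b-t|\}$, applying \eqref{packing} with $r=2^my$, $m\ge0$, gives
\[
 \sum_{b\in B}\Big(1-\Big|\frac{w-b}{w-\bar b}\Big|^2\Big)
 =\sum_{b\in B}\frac{4y\on{Im}b}{|w-\bar b|^2}\le C\sum_{m\ge0}2^{-m}.
\]
By \eqref{grid}, all $b\in B$ satisfy $|w-b|\ge cy$, with the possible exception of an endpoint of $e$ nearest to $w$. As $|w-\bar b|\le|w-b|+2y$, the corresponding factors of $\be$ have modulus at least $c$. By the last display, their product is then bounded below as well. Thus $|\be(w)|\ge c\,|w-v|/|J|$, where $v$ is that endpoint, and the assertion follows by integration.
\end{proof}

\subsection{End of the proof of Proposition~\ref{local}}\label{ssec:matrix}

For $w\in\Om\setminus(\Ga\cup B)$ put
\[
 A(w)=\sum_{x\in\pi^{-1}(w)}\ze(x)\,\Pi(x).
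\]
Then $|A|\le C|\be|^{-1+1/n}$. In particular $A=O(|w-b|^{-1+1/n})$ at $b\in B$. So the singularities inside the faces are removable, and the vertices do not affect the formulas of Cauchy and Stokes on a face.

Near the real axis only good models occur. By \eqref{limit} and the continuity of the $\la_j$, the value of $\ze$ on the $j$th sheet tends to $\la_j(t)$ as $w\to t\in(-8\de,8\de)$. By Lemma~\ref{frame}, $A(w)$ converges, locally uniformly in $t$, to a real symmetric matrix $A(t)$ with characteristic polynomial $P_a(t)$. It remains to estimate this representation.

Let $\De=\{|w|<2\de\}$ and extend $A$ to the lower half of $\De$ by $A(\bar w)=\overline{A(w)}$. If a face $F$ meets $\De$ and $J=J(F)$, then $R_J\subseteq\Om$. Cauchy's formula on $F$ and Lemma~\ref{edge} give
\[
 \|A\|_{L^1(F)}\le C|J|\int_{\p F}|A|\,|dw|\le C|J|^2.
\]
Summing over the faces, we get $\|A\|_{L^1(\De)}\le C$. By Lemmas~\ref{match} and~\ref{edge}, the boundary values $A^\pm$ from the two sides of an edge $e\subseteq R_J$ satisfy
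\begin{equation}\label{jump}
 \int_{e\cap\De}|A^+-A^-|\,|dw|\le C|J|^{\si+1}.
\end{equation}

Apply Stokes' formula on the parts of the faces and of their mirror images in $|\on{Im}w|>\ep$. As $\ep\to0$, the integrals over the lines $\on{Im}w=\pm\ep$ cancel, because $A$ has the same limit from both sides of $\R$. Hence $\bar\p A=\omega$ on $\De$ in the sense of distributions, where $\omega$ is a finite matrix-valued measure carried by the edges and their mirror images, with density of norm $\frac12|A^+-A^-|$. Its Cauchy transform
\[
 u(w)=\frac1\pi\int_\De\frac{d\omega(\xi)}{w-\xi}
\]
satisfies $\bar\p u=\omega$ and $\|u\|_{L^1(\De)}\le C$. So $A=u+g$ almost everywhere, with $g$ holomorphic and $\|g\|_{L^1(\De)}\le C$. In particular, $\|g\|_{\tau,[-\de,\de]}\le C$.

Write $u=\sum_\nu u_\nu$, where $u_\nu$ is the contribution of the sides of the rectangles of generation $\nu$ and of their mirror images. For real $t$ and $0\le m\le\lceil\tau\rceil$, \eqref{jump} gives
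\[
 |u_\nu^{(m)}(t)|\le C\sum_{J\text{ of generation }\nu}\frac{|J|^{\si+1}}{(|J|+|t-t_J|)^{m+1}}
 \le C(\nu+1)\,2^{-\nu(\si-m)}.
\]
Interpolating between two consecutive values of $m$, we find $\|u_\nu\|_{\tau,[-\de,\de]}\le C(\nu+1)2^{-\nu(\si-\tau)}$. Since $\tau<\si$, it follows that $\|u\|_{\tau,[-\de,\de]}\le C$.

Finally, $A(t)=u(t)+g(t)$ for all $t\in[-\de,\de]$. To see this, take means over discs about $t$ whose radii tend to $0$. The means of $A$ tend to $A(t)$. Those of $u$ tend to $u(t)$ by dominated convergence, because the mean of $|w-\xi|^{-1}$ is at most $C|t-\xi|^{-1}$, which is $|\omega|$-integrable by the computation for $m=0$. Proposition~\ref{local} is proved. \qed

\subsection{Bounds for \texorpdfstring{$p=n$}{p=n}}

Let $P_a$ be a $\La^N$-curve of hyperbolic polynomials in Tschirnhausen form on $I$, and define
\begin{equation}\label{rho}
 \rho(t)=\max_{0\le i\le\ell}|a_2^{(i)}(t)|^{1/(2s-i)}.
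\end{equation}
Choose $\eta\le1$ such that $I_1$ contains the $2\eta$-neighborhood of $I_0$, and let $I'$ be the $\eta$-neighborhood. Both sides of \eqref{bound} are homogeneous under the substitution $a_j\mapsto\theta^ja_j$, $A\mapsto\theta A$. So we may assume that $\max_j\|a_j\|_{N,I_1}^{1/j}$ equals a constant $c(n,s,I_0,I_1)$ which is so small that
\[
 [a_2]_{2s,I_1}\le1,\qquad[a_j]_{N,I_1}\le1,\qquad\rho\le\eta\ \text{ on }I_1.
\]

Let $t_0\in G:=\{t\in I':\rho(t)>0\}$ and $\rho_0=\rho(t_0)$, and put
\[
 \underline a_j(t)=\rho_0^{-js}a_j(t_0+\rho_0t),\qquad|t|\le1.
\]
Then $\max_{i\le\ell}|\underline a_2^{(i)}(0)|=1$ and $[\underline a_2]_{2s,[-1,1]}\le1$. So $\underline a_2$ is bounded by $C(n,s)$, and by \eqref{dominant} so are all $\underline a_j$. Also $[\underline a_j]_{N,[-1,1]}\le\rho_0^{N-js}\le1$. Thus $P_{\underline a}$ satisfies the Assumption with $M=C(n,s)$. The derivatives $\underline a_2^{(i)}$, $i\le\ell$, have a modulus of continuity depending only on $s$. Hence there is $c_0=c_0(n,s)\le\frac12$, not larger than the $\de$ of Proposition~\ref{local}, such that
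\begin{equation}\label{slow}
 \tfrac12\le\rho(t)/\rho(t_0)\le2\quad\text{for }|t-t_0|\le c_0\rho(t_0).
\end{equation}

Scaling back the representation of $P_{\underline a}$, we get a $\La^\tau$-representation of $P_a$ on $|t-t_0|\le c_0\rho_0$ whose norm $\|\cdot\|_s$ on this interval is at most $C\rho_0^s$. Apply Lemma~\ref{patch} with $r(t)=c_0\min\{\rho(t),\on{dist}(t,\p I')\}$, which equals $c_0\rho(t)$ on $I_0$. Writing $s=k+\al$ as before, we obtain a representation $A$ on $G$ with
\begin{equation}\label{whitney}
 |A^{(i)}(t)|\le C\rho(t)^{s-i}\quad(i\le k),\qquad[A]_{s,\frac12J_t}\le C,\qquad t\in G\cap I_0.
\end{equation}

Where $\rho=0$ we have $P_a=Z^n$, and we set $A=0$. If $t,t'\in I_0$ and $\rho(t')=0$, then $c_0\rho(t)\le|t-t'|$ by \eqref{slow}. So \eqref{whitney} shows, by induction on the order, that $A$ is $C^k$ on $I_0$ and that its derivatives up to order $k$ vanish where $\rho=0$. Now let $t\ne t'$ in $I_0$, with $\rho(t')\le\rho(t)$. Then
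\[
 |A^{(k)}(t)-A^{(k)}(t')|\le C|t-t'|^\al.
\]
This follows from the second estimate in \eqref{whitney} if $|t-t'|\le c_0\rho(t)/2$, and from the first one otherwise. We have proved \eqref{bound}.

\begin{remark}\label{rem}
Let $J$ be a compact interval with $2J\subseteq I$, and take for $I_0$ and $I_1$ the interiors of $\frac32J$ and $2J$. By affine invariance, we get a representation on $J$ with
\[
 \|A\|_{s,J}\le C(n,s)\max_j\|a_j\|_{ns,2J}^{1/j}.
\]
If $s$ is an integer, $a_1=0$, and $\rho$ has no zero in $2J$, then this representation is $C^s$, because it is glued from pieces of class $\La^\tau\subseteq C^s$.
\end{remark}

\subsection{Global representations and the case \texorpdfstring{$p<n$}{p<n}}\label{ssec:global}

Let $P_a$ be as in the first part of Theorem~\ref{main}. By Lemma~\ref{split}, near each point of $I$ it is a product of $\La^{ps}$-curves of hyperbolic polynomials of degrees at most $p$. Each factor locally has a $\La^s$-representation, by \eqref{bound}, and the direct sum represents $P_a$. Cover $I$ by a locally finite chain of open intervals carrying such representations. Gluing consecutive ones by Lemma~\ref{glue}, on disjoint compact intervals in the overlaps, gives a representation on $I$. Theorem~\ref{main} is proved. \qed

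%----------------------------------------------------------------------
\section{Proof of Theorem~\ref{mainCk}}
%----------------------------------------------------------------------

Lemma~\ref{glue} preserves the class $C^k$. So, as in Subsection~\ref{ssec:global}, we may assume that $p=n\ge2$ and that $I$ is bounded, and also that $a_1=0$. Put
\[
 F_0=\{t\in I:a_2^{(i)}(t)=0\text{ for all }i<2k\},\qquad F=\{t\in F_0:a_2^{(2k)}(t)=0\}.
\]
These sets are closed in $I$, and the points of $F_0\setminus F$ are isolated zeros of $a_2$. For $k=1$ this is the distinction of cases made in \cite[Section 5]{PR15}.

\subsection{Zeros of order exactly \texorpdfstring{$2k$}{2k}}

\begin{lemma}\label{isolated}
$P_a$ has a $C^k$-representation near each point of $F_0\setminus F$.
\end{lemma}

\begin{proof}
Let the point be $0$. By \eqref{dominant}, $a_j(t)=O(|t|^{jk})$. Since $a_j$ is $C^{nk}$, there are numbers $b_j^0$ such that $r^{-jk}a_j(rt)\to b_j^0t^{jk}$ in $C^{nk}([-2,2])$ as $r\to0$. For $b_j(t)=t^{-jk}a_j(t)$ and $J_t=[t-|t|/4,t+|t|/4]$ this implies
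\[
 \|b_j-b_j^0\|_{nk,2J_t}\to0\quad\text{as }t\to0.
\]
The polynomial $P_{b^0}$ is hyperbolic, with $b_1^0=0\ne b_2^0$. So its distinct roots $\ga_q$ have multiplicities $n_q<n$. By Lemma~\ref{split}, for small $t\ne0$,
\[
 P_b(t)(Z)=\prod_qQ_q(t)(Z-\ga_q),
\]
where $Q_q(t)$ is monic and hyperbolic of degree $n_q$. Its non-leading coefficients are analytic functions of $b(t)$ which vanish at $b^0$, so they tend to $0$ in the norm $\|\cdot\|_{nk,2J_t}$.

Remark~\ref{rem} with $s=nk/n_q>k$ gives $C^k$-representations of $Q_q$ on $J_t$ whose norms $\|\cdot\|_{k,J_t}$ tend to $0$. Apply Lemma~\ref{patch} on a small punctured neighborhood $G$ of $0$, with $r(t)=\on{dist}(t,\p G)/4$. We get a $C^k$-representation $B_q$ of $Q_q$ on $G$ with $t^iB_q^{(i)}(t)\to0$ as $t\to0$, for $i\le k$. By the Leibniz rule,
\[
 t^k\bigoplus_q\big(\ga_q\Id+B_q(t)\big),
\]
extended by $0$ at $t=0$, is of class $C^k$. It represents $P_a$.
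\end{proof}

\subsection{A representation off \texorpdfstring{$F_0$}{F0}}

Let $G=I\setminus F_0$ and $\de(t)=\on{dist}(t,\R\setminus G)$, and let $J_t$ have center $t$ and radius $\de(t)/4$. Put $m(t)=\max_j\|a_j\|_{nk,2J_t}^{1/j}$. We claim that, as $t\to t_0$ in $G$,
\begin{equation}\label{small}
 m(t)=O(\de(t)^k)\ \text{ if }t_0\in F_0,\qquad m(t)=o(\de(t)^k)\ \text{ if }t_0\in F.
\end{equation}
Indeed, Taylor's formula at a point of $F_0$ nearest to $t$ gives
\[
 \sup_{2J_t}|a_2|\le C\de(t)^{2k}\sup_{|t'-t|\le\de(t)}|a_2^{(2k)}(t')|.
\]
Together with \eqref{dominant}, this takes care of $\sup_{2J_t}|a_j|$. The other term in $\|a_j\|_{nk,2J_t}$ is $\de(t)^{nk}\sup_{2J_t}|a_j^{(nk)}|$. It is $o(\de(t)^{jk})$ for $j<n$, and $O(\de(t)^{nk})$ for $j=n$. If $t_0\in F$, then $a_n(t)=o(|t-t_0|^{nk})$, so $a_n^{(nk)}(t_0)=0$ and the last $O$ becomes $o$.

By Remark~\ref{rem} and Lemma~\ref{patch} with $s=k$, and by \eqref{small}, there is a $C^k$-representation $A$ on $G$ such that
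\[
 \ep(t):=\max_{i\le k}\de(t)^{i-k}|A^{(i)}(t)|
\]
is bounded near each point of $F_0$ and tends to $0$ at each point of $F$. We set $A=0$ on $F_0$.

\subsection{End of the proof}

We modify $A$ near each $t_1\in F_0\setminus F$. Let $\ep_1=\limsup_{t\to t_1}\ep(t)$. This number is finite, and it is positive since $a_2^{(2k)}(t_1)\ne0$. Let $A_1$ be the representation from Lemma~\ref{isolated}. Near $t_1$ we have $|A_1(t)|=|A(t)|\le2\ep_1|t-t_1|^k$. By Taylor's formula, $A_1$ therefore satisfies near $t_1$ the same estimates as $A$, namely
\begin{equation}\label{surgery}
 |A^{(i)}(t)|\le C(n,k)\,\ep_1|t-t_1|^{k-i},\qquad i\le k.
\end{equation}
Choose $r>0$ so small that these estimates hold for $0<|t-t_1|\le2r$, and that $6r$ is less than the distance from $t_1$ to $\p I$ and to the other points of $F_0$. Replace $A$ by $A_1$ on $[t_1-r,t_1+r]$, and glue by Lemma~\ref{glue} on the two intervals where $r\le|t-t_1|\le2r$. The new curve is $C^k$ near $[t_1-2r,t_1+2r]$ and satisfies \eqref{surgery} on this interval.

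The intervals so obtained are pairwise disjoint and locally finite in $I\setminus F$. After all modifications, $A$ is thus a representation on $I$ which is $C^k$ on $I\setminus F$. Let $t_0\in F$. If $t$ lies in the interval about $t_1$, then $|t-t_1|\le|t-t_0|$ and $|t_1-t_0|\le\frac32|t-t_0|$. Moreover, $\ep_1\to0$ as $t_1\to t_0$. Outside these intervals $A$ is unchanged, and $\de(t)\le|t-t_0|$. Hence
\[
 A^{(i)}(t)=o(|t-t_0|^{k-i})\quad\text{as }t\to t_0\text{ in }I\setminus F,\qquad i\le k.
\]
By induction on $i\le k$, the derivative $A^{(i)}$ exists on $I$, vanishes on $F$, and is continuous. Theorem~\ref{mainCk} is proved. \qed

\end{document}
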